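\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\MH}{\widehat{\mathcal M}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HO}{{\mathsf H}}
\newcommand{\GG}{{\mathsf G}}
\newcommand{\LL}{{\mathsf L}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\pb}{\overline{\psi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Kolmogorov property for the cubic NLS]{The cubic nonlinear Schr\"odinger equation in thermal equilibrium. The Kolmogorov property.}
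\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on the whole line with data taken from the Gibbs ensemble. For every temperature and chemical potential we prove that the flow is a Kolmogorov flow. In particular it is ergodic, is mixing of all orders and has countable Lebesgue spectrum. We also show that every eigenfunction of the associated Dirac operator travels with a deterministic velocity, given by an explicit analytic function of the eigenvalue. The proofs are based on the Weyl functions and on a variational formula of Atiyah--Hitchin type.
\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Statement of the problem.}
The cubic Schr\"odinger equation\footnote{A prime denotes $\partial/\partial x$.}
\begin{equation}\label{nls}
i\psi_t=-\psi''+2|\psi|^2\psi
\end{equation}
is a Hamiltonian system. Its equilibrium states are the Gibbs measures
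\begin{equation}\label{gibbs}
d\mu=\text{``}e^{-\beta H}d^\infty\psi\text{''},\qquad H=\int |\psi'|^2+|\psi|^4-\nu|\psi|^2\,dx,\qquad \beta>0,\ \nu\in\R .
\end{equation}
Bourgain constructed the flow and proved the invariance of $\mu$, first on the circle \cite{B1} and then on the line \cite{B2}.

On the circle this flow is far from ergodic. The spectrum of the Dirac operator
\begin{equation}\label{dirac}
D=2i\sigma_3(\partial_x-Y),\qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Y=\begin{pmatrix}0&\pb\\ \psi&0\end{pmatrix},
\end{equation}
is conserved, and the phase space is foliated by invariant tori. McKean and Vaninsky \cite{MV2} wrote the Gibbs ensemble in the corresponding action--angle variables. Vaninsky \cite{V} showed that the Poisson structure is carried by one function on the spectral curve, the Weyl function, through a deformation of the Atiyah--Hitchin bracket
\begin{equation}\label{AH}
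\{X(z),X(\la)\}=\frac{(X(z)-X(\la))^2}{z-\la}.
\end{equation}

On the line a typical potential has no spectral curve, but it still has Weyl functions, and its spectrum is still conserved. The basic question of statistical mechanics is whether $\mu$ is ergodic, or whether something of the tori survives. McKean and Vaninsky \cite{MV1} raised this question for nonlinear wave equations. In this paper we answer it for \eqref{nls}.

\subsection{The main results.}
For an initial value $\psi$ let $\psi(x,t)$ be the solution (see Lemma \ref{flow}), and put $T_{x,t}\psi=\psi(\cdot+x,t)$. This is an action of $\R^2$ preserving $\mu$. We write $\E$ for the integral over $\mu$. An automorphism $T$ is a \emph{Kolmogorov automorphism} if for every finite measurable partition $\mathcal P$ the tail $\sigma$-algebra $\bigcap_n\bigvee_{k\ge n}T^{-k}\mathcal P$ is trivial.

\begin{thm}\label{main}
Let $\beta>0$ and $\nu\in\R$ be arbitrary.

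{\rm (i)} $T_{x,t}$ is a Kolmogorov automorphism for every $(x,t)\ne(0,0)$.

{\rm (ii)} For any $G_0,\dots,G_k\in L^\infty(\mu)$,
$$
\E\prod_{j=0}^k G_j\circ T_{x_j,t_j}\longrightarrow\prod_{j=0}^k\E G_j
$$
when all mutual distances between the points $(x_j,t_j)\in\R^2$ tend to infinity.
\end{thm}

Thus every measurable integral of motion is almost surely constant, and time averages equal Gibbs averages. Every initial distribution which is absolutely continuous with respect to $\mu$ converges to $\mu$ as $t\to\pm\infty$. A flow of Kolmogorov automorphisms is a Kolmogorov flow \cite{Ru}, and so has countable Lebesgue spectrum \cite{CFS}. In particular, the time correlation function of every centered observable in $L^2(\mu)$ is the Fourier transform of an integrable function.

The second theorem tells what has become of the conserved quantities.

\begin{thm}\label{vel}
For $\mu$-almost every $\psi$ the operator $D$ has an orthonormal basis of exponentially decaying eigenfunctions. The eigenvalues are simple and do not depend on time. Let $f(\cdot,t)$ be the normalized eigenfunction with eigenvalue $\la$ at time $t$, and let $x_\la(t)$ be the median, or any other fixed quantile, of $|f(x,t)|^2dx$. Then for every eigenvalue
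$$
\lim_{t\to\pm\infty}x_\la(t)/t=v(\la).
$$
The function $v$ is given by \eqref{vform}. It is deterministic and real analytic, and $v(\la)/\la\to2$ as $|\la|\to\infty$.
\end{thm}

\subsection{Earlier work.}
The Kolmogorov property is classical for the ideal gas \cite{VS} and for hard rods \cite{Si,AGL}. For nonlinear field equations much less is known. McKean \cite{Mc} proved ergodicity for the sinh-Gordon equation, using its light cone. Killip, Murphy and Vi\c{s}an \cite{KMV} constructed the KdV flow with white noise data and conjectured that it is mixing. This was recently proved by Zhang and Liu \cite{ZL}.

The paper \cite{ZL} is the closest to ours, and the following scheme is found there. One shows that a measure on potentials with a marked eigenvalue is invariant under double commutation, that eigenfunctions escape from bounded sets, and that the double commutations act ergodically. A Hopf argument then gives mixing. Here the measure is not Gaussian, the equation is different, and both conclusions are stronger. We obtain an almost sure law of motion with the exact velocity, and this law takes us from mixing to the Kolmogorov property. As far as we know, ergodicity of \eqref{gibbs} was open, and the Kolmogorov property had not been established for any nonlinear dispersive equation.

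A law like Theorem \ref{vel} is predicted by generalized hydrodynamics. For the Toda lattice it was proved by Aggarwal \cite{A}, with error bounds and by another method; see also \cite{AN}.

\subsection{The Hamiltonian flow of an eigenvalue.}
The argument is easiest to see in a simple model.

\begin{exa}{\bf The ideal gas.}
Displace one particle of a Poisson gas. The particle has nonzero velocity, so an observer at the origin soon sees no difference. Hence an event of the remote future is insensitive to the displacement of any single particle. Displacing all particles together, one finds that the event is translation invariant, and therefore trivial.
\end{exa}

For \eqref{nls} the particles are the eigenfunctions $f=(f_1,f_2)$. The displacement of a particle is the flow $\partial_s\psi=-2w$, where $w=f_2\bar f_1$. Formally this is the Hamiltonian flow of $\la/2$ for the bracket used in \cite{V}. The eigenvalues cannot be treated as smooth functions of $\psi$, so Liouville's theorem does not apply directly. We work with the Weyl function $X(z)$ at nonreal points instead. Its derivative along $w$ is
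$$
dX(z)[w]=i\bar w\,\frac{(X(z)-X(\la))^2}{z-\la},
$$
which has the form \eqref{AH}. The double zero of the numerator allows us to let $z\to\la$.

\subsection{Content of the paper.}
Section 2 describes the measure and the flow. Section 3 treats the spectral problem and contains the proof of Theorem \ref{vel}. In Section 4 we show that the flow of an eigenvalue preserves the natural measure and has no invariant functions of $\psi$ except constants. Theorem \ref{main} is proved in Section 5.

\section{The Gibbs ensemble.}

\subsection{The measure.}
Consider in $L^2(\C)$ the anharmonic oscillator
$$
\HO=-\tfrac1{4\beta}\Delta_q+\beta(|q|^4-\nu|q|^2)-E_0,
$$
with $E_0$ chosen so that the lowest eigenvalue is zero. The normalized ground state $\Omega>0$ is a radial Schwartz function which decays faster than any Gaussian. By definition $\mu$ is the law on $C(\R;\C)$ of the stationary diffusion with generator $-\Omega^{-1}\HO\Omega$. On an interval $[x_0,x_1]$ it has the density
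$$
\Omega(\psi(x_0))\,\Omega(\psi(x_1))\exp\int_{x_0}^{x_1}\big(E_0-\beta|\psi|^4+\beta\nu|\psi|^2\big)dx
$$
with respect to Brownian motion with generator $\Delta/4\beta$, started from Lebesgue measure.

The following facts are standard consequences. The measure $\mu$ is invariant under $\psi\mapsto e^{i\alpha}\psi$ and is mixing under translations. For a bounded interval $I$ the variable $\max_I|\psi|$ has Gaussian tails, and $\exp(C\int_I|\psi|^3)$ is integrable. Also $\|\psi(x)-\psi(y)\|_{L^r(\mu)}\le C_r|x-y|^{1/2}$ for $r<\infty$. We put
$$
K_x=1+\max_{|y-x|\le1}|\psi(y)| .
$$
For $\phi\in C_0^\infty$ the Cameron--Martin theorem gives
\begin{equation}\label{CM}
\E\,\Theta(\psi+\phi)=\E\big[\Theta(\psi)e^{-\beta(H(\psi-\phi)-H(\psi))}\big],
\end{equation}
where the difference of energies is defined by integration by parts. Finally, let $\varphi$ be smooth and real, zero for $x\le0$ and constant for $x\geq1$. Then
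\begin{equation}\label{gauge}
\text{the law of } e^{i\varphi}\psi \text{ is equivalent to }\mu .
\end{equation}
Indeed, on $[0,1]$ the factor $e^{i\varphi}$ adds a linear drift to Brownian motion, and Girsanov's theorem applies. Beyond $x=1$ one uses the Markov property and the rotation invariance.

\subsection{The flow.}
Let $\UU$ be the class of continuous distributional solutions of \eqref{nls} on $\R^2$ such that, on every bounded interval of time,
\begin{equation}\label{class}
|\psi(x,t)|^2\le C\log(2+|x|),\qquad \|\psi(\cdot,t)\|_{C^{1/3}[x,x+1]}\le C(1+|x|)^{1/100}.
\end{equation}
The next lemma is essentially due to Bourgain \cite{B2}; see also \cite{BS}. We give a proof because we need uniqueness in an explicit class.

\begin{lem}\label{flow}
A solution in $\UU$ is determined by its initial value. The set $\MM$ of these initial values is Borel, and $\mu(\MM)=1$. The maps $T_{x,t}$ form a Borel action on $\MM$ which preserves $\mu$. The maximum of $|\psi(x,t)|$ over a compact subset of $\R^2$ has all moments.
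\end{lem}

\begin{proof}
{\it Step 1. Uniqueness.} The difference $u=\psi_1-\psi_2$ of two solutions with the same data satisfies
$$
iu_t+u''=a_1u+a_2\bar u,\qquad a_1=2|\psi_1|^2+2|\psi_2|^2,\quad a_2=2\psi_1\psi_2 .
$$
Let $n_k=8^k$ and $I_k=[-n_k,n_k]$. Let $P_k$ be the Fourier multiplier $\chi(\cdot/n_k)$, where $\chi$ is a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Comparing Fourier supports we get
$$
P_k(a_1u)=P_k(a_1P_{k+1}u)+P_k\big((1-P_k)a_1\cdot(1-P_{k+1})u\big),
$$
and likewise for $a_2\bar u$. By \eqref{class} the last product has $L^2(I_{k+1})$ norm at most $Cn_k^{1/2-2/3+1/25}\le Cn_k^{-1/10}$. For $|t|\le1$ and $|x|\ge7n_k$ the kernel of $P_ke^{it\partial^2}$ is $O(|x|^{-10})$ uniformly in $k$, by nonstationary phase. So Duhamel's formula gives, for $d_k(t)=\|P_ku(t)\|_{L^2(I_k)}$ and $0\le t\le1$,
$$
d_k(t)\le C(k+1)\int_0^td_{k+1}(s)\,ds+Cn_k^{-1/10},\qquad d_k(t)\le Cn_k .
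$$
If $8Ct<1$, iteration yields
$$
d_k(t)\le Cn_k^{-1/10}\sum_{j\ge0}\binom{k+j}{j}(Ct)^j=C\,8^{-k/10}(1-Ct)^{-k-1}.
$$
For small $t$ this tends to zero as $k\to\infty$, so $u(t)=0$. The length of the step is uniform on bounded intervals of time, and negative times are similar.

{\it Step 2. Existence.} On a circle of length $l$ the equation is globally well posed in $L^2$ and preserves the periodic Gibbs measure $\mu_l$ \cite{B1}. On a fixed interval the density of $\mu_l$ with respect to $\mu$ tends to $1$ uniformly, because $e^{-l\HO}(q,q')/\Omega(q)\Omega(q')\to1$ uniformly \cite{DS}. Mollification in $x$ at scale $\delta$ changes the periodic solution by $O(\delta^{1/2})$ in $L^r(\mu_l)$. By \eqref{nls} the mollified solution has time derivative $O(\delta^{-3/2})$. Hence, locally and uniformly for large $l$,
$$
\|\psi(x,t)-\psi(y,s)\|_{L^r(\mu_l)}\le C_r\big(|x-y|+|t-s|^{1/2}\big)^{1/2}.
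$$
By Kolmogorov's criterion the periodic solutions are tight in $C(\R^2)$. Any limit is a random solution, stationary in $x$ and $t$, with law $\mu$ at each time. Its $C^{1/3}$ norm on a unit square, for the metric $|x-y|+|t-s|^{1/2}$, has all moments.

By Borel--Cantelli this norm is $O(n^{1/100})$ on the $n$-th square along a strip parallel to the $x$-axis. Take in this square a grid of mesh $1/n$. The Gaussian tails give $|\psi|^2=O(\log n)$ on the grid, and the oscillation in a cell is bounded. So the limit lies in $\UU$. Finally, restriction to $t=0$ is continuous and injective on the Borel set $\UU$. Therefore its image and its inverse are Borel.
\end{proof}

\subsection{The auxiliary linear problem.}
The equation $Df=zf$ is the first equation of the Zakharov--Shabat pair
\begin{equation}\label{ZS}
f'=Vf,\qquad f_t=V_3f,
\end{equation}
$$
V=-\tfrac{iz}2\sigma_3+Y,\qquad V_3=i\big(\tfrac{z^2}2+|\psi|^2\big)\sigma_3-zY-i\sigma_3Y'.
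$$
Our $\psi$ is not differentiable. However, $\psi'$ will only multiply functions $g$ with $g$ and $g'$ continuous, and then $\psi'g=(\psi g)'-\psi g'$ is a distribution. Mollification shows that the chain rule in $t$ holds for functions $g$ of this kind whenever $g_t=a_1+a_2'$ with continuous $a_1,a_2$. This justifies the computations below.

We always write $b=\Im z$, and for a solution $f$ we put
$$
\rho=|f_1|^2+|f_2|^2,\qquad p=|f_1|^2-|f_2|^2,\qquad w=f_2\bar f_1 .
$$
From \eqref{ZS}, for every complex $z$,
\begin{gather}
\rho'=bp+4\Re\pb w,\qquad p'=b\rho,\qquad w'=\psi\rho+i(\Re z)w,\label{xeq}\\
\rho_t+J'=0,\qquad J=2(\Re z)\rho-4\Im\pb w.\label{cons}
\end{gather}

\begin{lem}\label{lax}
Let $\psi\in\UU$ and $z\in\C$. Every nonzero solution of $f'=Vf$ at $t=0$ extends to a continuous nowhere vanishing solution of \eqref{ZS} on $\R^2$. The form $\rho\,dx-J\,dt$ has a $C^1$ primitive. Its level curves are graphs $x=\xi(t)$, $t\in\R$, with
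\begin{equation}\label{speed}
|\dot\xi|\le2|z|+2|\psi(\xi,t)| .
\end{equation}
They transport $\rho(x,0)dx$ to $\rho(x,t)dx$. In particular, the flow preserves $\int\rho\,dx$, and it preserves square integrability at either end of the line.
\end{lem}

\begin{proof}
Mollify $\psi$ in both variables. The curvature $\mathcal K=V_t-V_3'+[V,V_3]$ of the mollified function consists of its error in \eqref{nls}, so $\mathcal K\to0$ locally uniformly. Let the matrix $\Psi_\ep$, with $\Psi_\ep(0,0)=I$, solve the mollified time equation on the line $x=0$ and the mollified space equation everywhere. The defect $Q=\partial_t\Psi_\ep-V_3\Psi_\ep$ satisfies $Q'=VQ+\mathcal K\Psi_\ep$ and $Q(0,t)=0$. Hence $Q=o(1)\Psi_\ep(0,t)$.

Fix a bounded interval of time. Choose a bump $\phi$ of integral one near $x=0$, so narrow that
$$
A_\ep(t)=\int\phi\Psi_\ep\,dx=B_\ep(t)\Psi_\ep(0,t),\qquad \|B_\ep-I\|\le\tfrac12 .
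$$
In $\dot A_\ep=\int\phi(V_3\Psi_\ep+Q)dx$ integrate the term with $Y'$ by parts. We get a linear differential equation for $A_\ep$ whose coefficients converge uniformly. So $\Psi_\ep$ converges locally uniformly to a unimodular solution of \eqref{ZS}.

The form is closed by \eqref{cons}. On a level curve $\dot\xi=J/\rho$, which gives \eqref{speed}. By \eqref{class} such a curve exists for all time.
\end{proof}

\section{The spectral problem.}

\subsection{The Weyl functions.}
We use the standard Weyl theory \cite{LS}. For continuous $\psi$ the operator $D$ is self-adjoint. For $b>0$ there is, up to a factor, exactly one solution which is square integrable at $-\infty$, and one at $+\infty$. The Weyl functions are $X(x,z)=f_2/f_1$ for the left solution and $Z(x,z)=f_1/f_2$ for the right one. They are holomorphic in $z$, and
\begin{equation}\label{ric}
X'=\psi+izX-\pb X^2 .
\end{equation}
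The substitution $\psi(x)\mapsto\pb(-x)$ turns $X(x)$ into $-Z(-x)$. So every statement about $X$ has a counterpart for $Z$.

For the left solution $p(x)=b\int_{-\infty}^x\rho$ and $|\rho'|\le(b+2|\psi|)\rho$. Integration over $[x-1,x]$ gives $p/\rho\ge b/(b+2K_x)$. Since also $p'\ge bp$, we obtain
\begin{gather}
1-|X|^2\ge\frac b{b+2K_x},\qquad 1-|Z|^2\ge\frac b{b+2K_x},\label{low}\\
\rho(y)\le(1+2K_y/b)\,e^{-b(x-y)}|f_1(x)|^2,\qquad y\le x.\label{dec}
\end{gather}
Linearizing \eqref{ric}, we find the derivative of $X$ along a perturbation $\phi$ of the potential:
\begin{equation}\label{grad}
dX(x)[\phi]=f_1(x)^{-2}\int_{-\infty}^x(f_1^2\phi-f_2^2\bar\phi)\,dy .
\end{equation}

Let $\GG(x,y)$ be the kernel of $(D-z)^{-1}$. On the diagonal its entries $U=\GG_{21}$, $W=\GG_{12}$ and its trace $R$ are
\begin{equation}\label{green}
U=\frac i2\frac X{1-XZ},\qquad W=\frac i2\frac Z{1-XZ},\qquad R=\frac i2\frac{1+XZ}{1-XZ}.
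\end{equation}
They are bounded by $1+2K_x/b$ and satisfy
\begin{equation}\label{geq}
U'=\psi R+izU,\qquad W'=\pb R-izW,\qquad R'=2(\pb U+\psi W).
\end{equation}
The function $\Im R(x,z)$ equals $\int\Im(\la-z)^{-1}\operatorname{tr}d\Sigma_x(\la)$, where $\Sigma_x$ is the matrix spectral measure at $x$. We have $d\Sigma_x=M\,d\Sigma_0\,M^*$, where $M=M(x,\la)$ is the transition matrix from $0$ to $x$. Each $\Sigma_x$ has the same null sets as the spectral resolution of $D$. Taking $z=i$ we get
\begin{equation}\label{trace}
\int\frac{\operatorname{tr}d\Sigma_x(\la)}{1+\la^2}\le3K_x .
\end{equation}
When the spectrum is pure point, $\Sigma_x=\sum_\la f(x)f(x)^*\delta_\la$, the sum being over normalized eigenfunctions.

\subsection{The averaged Weyl function.}
We compute the averages of $X$ by a recursion for its moments, a device which goes back to Berezinskii \cite{Be}. Let $\mathcal H_n\subset L^2(\C)$ consist of the functions with $g(e^{i\alpha}q)=e^{in\alpha}g(q)$. In $\mathcal H=\bigoplus_{n\ge1}\mathcal H_n$ put
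$$
(Ag)_n=\tfrac1n\HO g_n,\qquad (Bg)_n=\bar qg_{n+1}-qg_{n-1},\qquad e=(q\Omega,0,0,\dots),
$$
where the term $qg_{n-1}$ is omitted for $n=1$. Inner products are antilinear in the first argument.

On $\mathcal H_n$ we have $\HO\ge n^2/(4\beta|q|^2)+\beta|q|^4/2-C$. The right side is at least $cn|q|-C$, and at least $cn^{4/3}-C$. Also $\HO$ has a spectral gap and $\Omega\in\mathcal H_0$. Therefore $A\ge\delta_0>0$ and $|q|\le CA$. So the skew form of $B$ is bounded by the form of $A$, and $\LL=A+B$ is an m-sectorial operator with $\Re\LL\ge\delta_0$. The vector
$$
g(z)=(\LL-iz)^{-1}e
$$
is therefore holomorphic for $\Im z>-\delta_0$, a region which contains the real axis. Define
$$
\gamma(z)=\tfrac b2+\Re\langle e,g\rangle,\qquad \eta(z)=\Re\big(\tfrac{iz^2}2-z\langle e,g\rangle+i\langle Ae,g\rangle\big),
$$
and for real $\la$
\begin{equation}\label{vform}
v(\la)=-\frac{\eta(\la)}{\gamma(\la)}=\la+\frac{\Im\langle Ae,g(\la)\rangle}{\Re\langle e,g(\la)\rangle}.
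\end{equation}

\begin{lem}\label{aver}
For $b>0$ we have $\E\,\pb X=\langle e,g\rangle$ and $\E\,\pb X'=\langle Ae,g\rangle$. On the real axis $\gamma>0$. The function $v$ is real analytic, and $v(\la)/\la\to2$ at infinity. In particular, $v$ takes each value only finitely many times.
\end{lem}

\begin{proof}
Let $h_n(q)=\Omega(q)\,\E[X(0)^n\,|\,\psi(0)=q]$. Then $h_0=\Omega$, and $h_n\in\mathcal H_n$ by rotation invariance. The process $X(x)$ is $C^1$ and depends only on the potential to the left of $x$. For $\phi\in C_0^\infty(\C)$ the mean of $(\phi/\Omega)(\psi(x))X(x)^n$ does not depend on $x$. It\^o's formula and \eqref{ric} give
\begin{equation}\label{rec}
\HO h_n=n(qh_{n-1}+izh_n-\bar qh_{n+1}),\qquad n\ge1,
\end{equation}
in distributions. This holds also in the operator sense, since $C_0^\infty$ is a core for $\HO$. By \eqref{low},
$$
\sum_n\|(1+|q|)h_n\|^2\le\E\frac{(1+|\psi|)^2}{1-|X|^2}<\infty .
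$$
Hence $h=(h_n)_{n\geq1}$ lies in the domain of $A$, and \eqref{rec} reads $(\LL-iz)h=e$. So $h=g$, which gives the first formula. The second follows from \eqref{ric} and \eqref{rec} with $n=1$.

For real $\la$ we have $\gamma=\Re\langle(\LL-i\la)g,g\rangle=\|A^{1/2}g\|^2>0$. By sectoriality $-i\la(\LL-i\la)^{-1}\to I$ strongly as $|\la|\to\infty$. Since $e$ is in the domain of $\LL$,
$$
g=i\la^{-1}e+\la^{-2}\LL e+o(\la^{-2}).
$$
Thus $\la^2\gamma$ and $\la\Im\langle Ae,g\rangle$ both tend to $\langle e,Ae\rangle>0$.
\end{proof}

\subsection{Localization.}

\begin{lem}\label{loc}
Almost surely the spectrum of $D$ is pure point and all eigenfunctions decay exponentially. A fixed real number is almost surely not an eigenvalue.
\end{lem}

\begin{proof}
We follow Kotani's method \cite{Ko}. The Lyapunov exponent
$$
\Gamma(z)=\inf_{x>0}x^{-1}\E\log\|M(x,z)\|
$$
is upper semicontinuous. For $b>0$ the left solution satisfies $(\log|f_1|)'=b/2+\Re\pb X$, so it grows at the rate $\gamma(z)$. Hence $\Gamma(z)\ge\gamma(z)$, and in the limit $\Gamma(\la)\ge\gamma(\la)>0$ for all real $\la$.

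By Oseledets' theorem, for each $\la$ the following holds almost surely: at each end of the line one solution decays exponentially, and all solutions independent of it grow exponentially. Let $\mathcal N(\psi)$ be the set of $\la$ for which this fails, together with the given fixed number. By Fubini's theorem it almost surely has Lebesgue measure zero.

Let $\varphi$ be a nondecreasing nonconstant function as in \eqref{gauge}, and let $\psi_\alpha=e^{i\alpha\varphi}\psi$. Then $\mathcal N(\psi_\alpha)=\mathcal N(\psi)$. Multiplication by $e^{-i\alpha\varphi\sigma_3/2}$ makes $D+\alpha\varphi'$ unitarily equivalent to the operator with potential $\psi_\alpha$. We use the spectral averaging theorem \cite[Section 4]{CH}: if $D$ is self-adjoint, $Q\ge0$ is bounded and $\mathcal N$ is Lebesgue null, then $Q^{1/2}1_{\mathcal N}(D+\alpha Q)Q^{1/2}=0$ for almost all $\alpha$. With $Q=\varphi'$ it shows that $\Sigma_x(\mathcal N)=0$ for the potential $\psi_\alpha$ at some $x$, and hence at all $x$. By \eqref{gauge} and Fubini's theorem, $\Sigma_0(\mathcal N(\psi))=0$ for almost every $\psi$.

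Integrate \eqref{trace} against $(1+x^2)^{-1}dx$. We see that for $\Sigma_0$-almost every $\la$ there is a nonzero solution with $\int\rho\,(1+x^2)^{-1}dx<\infty$. If $\la\notin\mathcal N$, this solution must decay exponentially at both ends. So $\Sigma_0$ is carried by the countable set of eigenvalues. No eigenvalue lies in $\mathcal N$, since each is an atom of $\Sigma_0$.
\end{proof}

The eigenvalues are simple because Wronskians are constant. We introduce the marked phase space and its $\sigma$-finite measure:
$$
\MH=\{(\psi,\la):\ \psi\in\MM,\ \la\text{ is an eigenvalue}\},\qquad \int F\,dm=\E\sum_\la F(\psi,\la).
$$
On $\MH$ the symbols $\rho$, $w$ refer to the normalized eigenfunction. For it $p=0$, so we can write
$$
w=\tfrac12\rho e^{i\theta},\qquad N(x)=\int_{-\infty}^x\rho\,dy\in(0,1).
$$
The functions $\rho$ and $w$ are the limits of $-i\ep R$ and $-i\ep U$ at $z=\la+i\ep$, so all these objects are Borel. By Lemma \ref{lax} the maps $T_{x,t}(\psi,\la)=(T_{x,t}\psi,\la)$ act on $\MH$ and preserve $m$.

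We also put $dm_0=\rho(0)\,dm$. By \eqref{trace}, for a bounded interval $I$ and $F\ge0$,
\begin{equation}\label{palm}
\int_{\la\in I}F(\psi)\,dm_0\le C_I\,\E[K_0F].
\end{equation}

\subsection{The motion of eigenfunctions.}
We can now complete the proof of Theorem \ref{vel}. We restrict $\la$ to a bounded interval, so that $m_0$ is finite. Let $\xi_x(t)$ be the level curve of Lemma \ref{lax}, for the eigenfunction, which starts at $x$. These curves are exactly the quantiles. Write $\xi=\xi_0$.

{\it Step 1. The flow $\Phi_t(\psi,\la)=T_{\xi(t),t}(\psi,\la)$ preserves $m_0$.} Let $F\ge0$ and $k(x)=\rho(x,0)F(T_{\xi_x(t),t}(\psi,\la))$. By translation invariance,
$$
\int F\circ\Phi_t\,dm_0=\int dm\int_{0\le x<1}k(x)\,dx .
$$
Split the integral according to the integer part $n$ of $\xi_x(t)$, translate the $n$-th piece by $n$, and add the pieces. The result is
$$
\int dm\int_{0\le\xi_x(t)<1}k(x)\,dx=\int dm\int_0^1\rho(y,t)\,F\circ T_{y,t}\,dy=\int F\,dm_0 .
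$$

The variable $K_*=\sup_{|t|\le1,\,x\in\R}(1+|\psi(x,t)|)(1+|x|)^{-1/2}$ has all moments for $\mu$ by Lemma \ref{flow}, and for $m_0$ by \eqref{palm}. By \eqref{speed}, $|\xi(t)|\le CK_*^2$ for $|t|\le1$. Birkhoff's theorem now shows that $\xi(t)/t$ has $m_0$-almost everywhere a finite limit $\bar v$, the same for $t\to+\infty$ and $t\to-\infty$.

{\it Step 2. The growth of the Weyl solution.} Let $b>0$. The left solution remains the left solution for all time. For it put $u_z(x,t)=\log|f_1(x,t)/f_1(0,0)|$. By \eqref{ZS},
\begin{equation}\label{coc}
u_z'=\tfrac b2+\Re\pb X,\qquad \partial_tu_z=\Re\big(\tfrac{iz^2}2-z\pb X+i\pb X'\big)+(\Im\pb X)' .
\end{equation}
Thus $u_z$ is an additive cocycle over $T$. Replace $X'$ by \eqref{ric} and integrate the second equation against a bump function of $x$. Together with the first equation this expresses $u_z(x,1)$ by integrals of polynomials in $z,\psi,X$ and their conjugates, over $|y|\le|x|+1$, $0\le t\le1$. Since $|X|\le1$, we get for bounded $z$
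\begin{equation}\label{dom}
|u_z(x,1)|\le C(1+|x|)^2K_*^2 .
\end{equation}
By stationarity and Lemma \ref{aver}, the same expression gives $\E u_z(0,1)=\eta(z)$.

The limit of $u_z(0,n)/n$ exists almost surely. It is invariant under translations, because the law of $u_z(x,n)-u_z(0,n)$ does not depend on $n$. So it equals $\eta(z)$. The ergodic theorem in $x$, applied at time $n$, gives for every $C$
$$
n^{-1}\sup_{|x|\le Cn}|u_z(x,n)-u_z(0,n)-\gamma(z)x|\to0
$$
in probability. By \eqref{palm} it follows that $u_z(\xi(n),n)/n\to\eta(z)+\gamma(z)\bar v$ in $m_0$-measure. But $u_z(\xi(n),n)$ is a Birkhoff sum for $\Phi_1$. If $\mathcal I$ denotes the invariant $\sigma$-algebra of $\Phi_1$, we conclude that
\begin{equation}\label{key}
\E_{m_0}[u_z(\xi(1),1)\,|\,\mathcal I]=\eta(z)+\gamma(z)\bar v .
\end{equation}

{\it Step 3. The limit $z\to\la$.} The function $\la$ is $\mathcal I$-measurable. So \eqref{key} holds with $z=\lfloor k\la\rfloor/k+i\ep$. By continuity in $z$ and \eqref{dom}, it holds with $z=\la+i\ep$.

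Let $\ep\to0$. At each point $(x,t)$ the function $X$ tends to the ratio $f_2/f_1$ for the eigenfunction; see Lemma \ref{julia} below. The equations \eqref{coc} hold for the eigenfunction as well. Hence, with domination by \eqref{dom},
$$
u_z(\xi(1),1)\to\tfrac12\log\rho(\xi(1),1)-\tfrac12\log\rho(0,0).
$$
The limit is an integrable coboundary for $\Phi_1$. Its Birkhoff averages tend to zero in measure, so its conditional expectation vanishes. We obtain $\eta(\la)+\gamma(\la)\bar v=0$, that is, $\bar v=v(\la)$.

The measures $m_0$ and $m$ have the same null sets. By translation invariance the curves $\xi_x$ with integer $x$ have the same velocity, and every other level curve lies between two of them. \qed

\begin{lem}\label{julia}
Let $(\psi,\la)\in\MH$ and $z=\la+i\ep$, $\ep\downarrow0$. At every point $x$,
$$
X=e^{i\theta}\Big(1-\ep\frac N\rho+o(\ep)\Big),\qquad Z=e^{-i\theta}\Big(1-\ep\frac{1-N}\rho+o(\ep)\Big).
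$$
Moreover, for any $z$ with $b>0$,
\begin{equation}\label{bessel}
\sum_\la\rho\,\frac{|X(z)-e^{i\theta}|^2}{|z-\la|^2}\le\frac{1-|X(z)|^2}{2b},
\end{equation}
and the same holds with $Z$ and $e^{-i\theta}$.
\end{lem}

\begin{proof}
Take $x=0$ and $f_1(0)=\sqrt{\rho/2}$. Let $h$ be the left solution with $h_1(0)=1$. In $L^2(-\infty,0)$ we have $b\|h\|^2=1-|X|^2$. Integrating $(f^*\sigma_3h)'=-\frac i2(z-\la)f^*h$ we get
\begin{equation}\label{wr}
f_1(0)(1-e^{-i\theta}X)=-\tfrac i2(z-\la)\langle f,h\rangle .
\end{equation}
So \eqref{bessel} is Bessel's inequality for $h$ extended by zero.

For $z=\la+i\ep$ the identity \eqref{wr} gives $\ep\|h\|^2\le2|1-e^{-i\theta}X|\le\ep\|h\|/f_1(0)$. Thus $\|h\|$ is bounded and $X\to e^{i\theta}$. Then $h\to f/f_1(0)$ locally uniformly, and hence weakly. Therefore $\langle f,h\rangle\to N/f_1(0)$, and \eqref{wr} gives the expansion.
\end{proof}

\section{The flow of an eigenvalue.}

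\subsection{Double commutation.}
The following transformation is classical; for Dirac operators see \cite{Te}. For $(\psi,\la)\in\MH$ and $c=e^s-1$ put
\begin{equation}\label{dc}
\psi_s=\psi-\frac{2cw}{1+cN},\qquad f_s=\frac{e^{s/2}f}{1+cN},\qquad N_s=\frac{e^sN}{1+cN},
\end{equation}
and $S_s(\psi,\la)=(\psi_s,\la)$.

\begin{lem}\label{comm}
The maps $S_s$ form a flow on $\MH$ which commutes with all $T_{x,t}$. Along it
\begin{equation}\label{seq}
\partial_s\psi=-2w,\qquad\partial_sw=w(1-2N),\qquad\partial_sN=N(1-N),
\end{equation}
and $|\psi_s-\psi|\le e^{|s|}\rho$ at every point.
\end{lem}

\begin{proof}
Using $|f_1|=|f_2|$ one checks that $f_s$ solves $f'=Vf$ with the potential $\psi_s$, and that $N_s'=|f_s|^2$. The group law, \eqref{seq} and the bound follow from \eqref{dc}.

Now apply \eqref{dc} at every time. By Lemma \ref{flow} it remains to show that the result belongs to $\UU$. Write it as $\psi+hw$, where $h=-2c/(1+cN)$. We have
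$$
h'=\tfrac12h^2\rho,\qquad h_t=-\tfrac12h^2J,\qquad w_t=(i\psi'-\la\psi)\rho-i(\la^2+2|\psi|^2)w .
$$
With \eqref{xeq} and $\rho=2|w|$ this gives
$$
i(hw)_t+(hw)''=h(4|\psi|^2w+2\psi^2\bar w)+h^2(4\psi|w|^2+2\pb w^2)+2h^3|w|^2w .
$$
The right side is $2|\psi+hw|^2(\psi+hw)-2|\psi|^2\psi$, so \eqref{nls} holds. From $\int\rho=1$ and $|\rho'|\le2|\psi|\rho$ we get $\rho(x)\le2K_x$ at each time. Hence $|hw|\le CK_x$ and $|(hw)'|\le CK_x^2$, and \eqref{class} is preserved.
\end{proof}

The aim of this section is the following result.

\begin{thm}\label{S}
{\rm (i)} The flow $S_s$ preserves $m$.

{\rm (ii)} Let $F$ be a bounded Borel function on $\MM$ such that, for every $s$, $F(\psi_s)=F(\psi)$ holds $m$-almost everywhere. Then $F$ is $\mu$-almost surely constant.
\end{thm}

\subsection{Integration by parts.}
We call a bounded real Borel function $G$ on $C(\R;\C)$ \emph{regular} if it is continuously differentiable along finite-dimensional spaces of test functions, with
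$$
dG[\phi]=2\Re\int G_\psi\phi\,dx,\qquad \|G_\psi\|_{L^2[x,x+1]}\le Ce^{-|x|/C}K_x\exp\Big(C\max_{[-C,C]}|\psi|\Big).
$$
The same integral defines $dG[w]$. A \emph{cylinder function} is a smooth bounded function, with bounded derivatives, of finitely many variables $\Re\int\phi\psi\,dx$, $\phi\in C_0^\infty$. Cylinder functions are regular. Put
$$
\Lambda_G(z)=\int(G_\psi U+\overline{G_\psi}W)\,dx .
$$
The spectral theorem gives $U-\overline W=2i\sum_\la w\,\Im(\la-z)^{-1}$ almost surely. Therefore
\begin{equation}\label{pois}
\Im\Lambda_G(z)=\sum_\la dG[w]\;\Im\frac1{\la-z}.
\end{equation}
By \eqref{trace} the function $(1+\la^2)^{-1}dG[w]$ belongs to $L^1(m)$.

The next lemma is an infinitesimal form of the invariance of $\mu$ under the commuting flows. For KdV and white noise compare \cite{KMV}.

\begin{lem}\label{ibp}
If $G$ is regular and $I$ is a bounded interval, then $\int_{\la\in I}dG[w]\,dm=0$.
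\end{lem}

\begin{proof}
A measure is determined by its Poisson integral. So by \eqref{pois} it suffices to prove that $\E\Lambda_G(z)=0$ for $b>0$.

{\it Step 1.} For a real test function $\phi$ let $\partial_\phi$, $\bar\partial_\phi$ denote the derivatives in $\zeta$, $\bar\zeta$ along $\psi+\zeta\phi$ at $\zeta=0$. Write $(\phi,u)=\int\phi u\,dx$ and $\mathcal E=-\psi''+(2|\psi|^2-\nu)\psi$. Differentiation of \eqref{CM} gives
$$
\E\,\partial_\phi\Theta=\beta\,\E\,\Theta\,(\phi,\overline{\mathcal E}),\qquad \E\,\bar\partial_\phi\Theta=\beta\,\E\,\Theta\,(\phi,\mathcal E).
$$
We take $\Theta=G\cdot(\phi,U)$ in the first formula and $\Theta=G\cdot(\phi,W)$ in the second. The differentiation is justified by \eqref{low}--\eqref{grad} and the exponential moments in Section 2.1. By the resolvent identity,
$$
\frac{\delta U(x)}{\delta\psi(y)}=-2i\,\GG_{22}(x,y)\GG_{11}(y,x),\qquad \frac{\delta W(x)}{\delta\pb(y)}=2i\,\GG_{11}(x,y)\GG_{22}(y,x).
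$$
The sum of these kernels is antisymmetric. Hence $\partial_\phi(\phi,U)+\bar\partial_\phi(\phi,W)=0$, and
\begin{equation}\label{one}
\E\big[(\phi,G_\psi)(\phi,U)+(\phi,\overline{G_\psi})(\phi,W)\big]=\beta\,\E\,G\big[(\phi,\overline{\mathcal E})(\phi,U)+(\phi,\mathcal E)(\phi,W)\big].
\end{equation}

{\it Step 2.} Let $\chi\in C_0^\infty$ be real, let $j_\ep$ be an even mollifier, and write $u^\ep=j_\ep*u$. Put $\phi(x)=\chi(x)j_\ep(y-x)$ in \eqref{one}, integrate over $y$, and let $\ep\to0$. The left side tends to $\E\int\chi^2(G_\psi U+\overline{G_\psi}W)dx$.

On the right use $\chi\psi''=(\chi\psi)''-2(\chi'\psi)'+\chi''\psi$. Since $U,W,R$ are $C^1$, the only term which needs care is
$$
\int\big((\chi U)'\big)^\ep\big((\chi\pb)^\ep\big)'+\big((\chi W)'\big)^\ep\big((\chi\psi)^\ep\big)'\,dx .
$$
By \eqref{geq}, $(\chi U)'=R\chi\psi+(\chi'+iz\chi)U$ and $(\chi W)'=R\chi\pb+(\chi'-iz\chi)W$. The second summands are $C^1$, and we integrate them by parts. For the first summands note that $(R\chi\psi)^\ep-R(\chi\psi)^\ep=O(\ep)$ and $((\chi\psi)^\ep)'=o(1/\ep)$ uniformly, and likewise for $\pb$. So they contribute
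$$
\int R\,\big(|(\chi\psi)^\ep|^2\big)'dx+o(1)\longrightarrow-\int\chi^2|\psi|^2R'\,dx .
$$
All these expressions are bounded by a polynomial in the maximum of $|\psi|$ near the support of $\chi$. So we may pass to the limit under $\E$.

In the limit, the terms which contain no derivative of $\chi$ are $\chi^2$ times
$$
-|\psi|^2R'-iz(\pb U'-\psi W')+(2|\psi|^2-\nu)(\pb U+\psi W)=\tfrac12(z^2-\nu)R' .
$$
This is a total derivative. Consequently
$$
\E\int\chi^2(G_\psi U+\overline{G_\psi}W)\,dx=\E\,G\int\big((\chi^2)'Q_1+\chi'^2Q_2+\chi\chi''Q_3\big)dx,
$$
where the $Q_j$ are polynomials in $\psi,\pb,U,W,R$. They are stationary and integrable.

{\it Step 3.} Replace $\chi$ by $\chi(x/L)$, where $\chi(0)=1$, and let $L\to\infty$. The left side tends to $\E\Lambda_G$. The terms with $Q_2,Q_3$ are $O(1/L)$. By the ergodic theorem the integral with $Q_1$ tends in $L^1(\mu)$ to $\E Q_1\cdot\int(\chi^2)'dx=0$.
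\end{proof}

\subsection{Invariance of the marked measure.}
We prove Theorem \ref{S}(i). Functions of $\psi$ alone do not locate the marked eigenfunction. We must extend Lemma \ref{ibp} to functions which also depend on $w(0)$ and $N(0)$. When the argument $x$ is omitted in this subsection, it is zero.

{\it Step 1. The Atiyah--Hitchin formula.} For $(\psi,\la)\in\MH$ and $b>0$,
\begin{equation}\label{ah}
dX[w]=i\bar w\,\frac{(X-e^{i\theta})^2}{z-\la},\qquad dZ[w]=-i\bar w\,\frac{(1-e^{i\theta}Z)^2}{z-\la}.
\end{equation}
Indeed, consider $Q=\rho X-w-\bar wX^2=-\bar w(X-e^{i\theta})^2$ as a function of $x$. By \eqref{xeq} and \eqref{ric},
$$
Q'=(iz-2\pb X)Q+i(z-\la)(w-\bar wX^2).
$$
If $h$ is the left solution, this says that $(h_1^2Q)'=i(z-\la)(h_1^2w-h_2^2\bar w)$. Integrate from $-\infty$ and compare with \eqref{grad}. The formula for $Z$ follows by reflection.

Put
$$
\omega_\ep(\psi,\la)=-i\ep U(0,\la+i\ep)=\frac{\ep X}{2(1-XZ)},
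$$
and let $d\omega_\ep$ be its derivative in $\psi$ at fixed $\la$. From \eqref{ah}, after factoring a difference of squares,
\begin{equation}\label{dom2}
d\omega_\ep[w]=-\frac\rho4\,\frac{(X-e^{i\theta})+X(1-e^{i\theta}Z)}{1-XZ}.
\end{equation}
Lemma \ref{julia} shows that at every point of $\MH$, as $\ep\to0$,
\begin{equation}\label{lim}
\omega_\ep\to w,\qquad -2\,d\omega_\ep[w]\to w(1-2N)=\partial_sw .
\end{equation}

{\it Step 2. A uniform bound.} Let $0<\ep<\delta<1$. Call an eigenvalue \emph{resonant} if $|\la|\le1/\delta$ and $\delta\le|\omega_\ep(\psi,\la)|\le1/\delta$. We claim that
\begin{equation}\label{res}
\sum_{\la\ \text{resonant}}\frac{|d\omega_\ep[w]|^2}{\rho}\le CK_0^2 ,
\end{equation}
where $C$ depends only on $\delta$.

At $z=\la+i\ep$, with $\la$ resonant, we have $|1-XZ|\le\ep/2\delta$. So $1-|X|$ and $1-|Z|$ are at most $\ep/2\delta$. Then $|X|\ge1/2$, which gives $|1-XZ|\ge\ep\delta/4$. By \eqref{dom2} the summand in \eqref{res} is at most
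\begin{equation}\label{term}
C\ep^{-2}\rho\,\big(|X(z)-e^{i\theta}|^2+|Z(z)-e^{-i\theta}|^2\big).
\end{equation}
Choose a maximal $\ep$-separated set of resonant eigenvalues, and call its elements centers. Let $\la_0$ be a center and $z_0=\la_0+i\ep$. If $|\la-\la_0|\le\ep$, the Schwarz--Pick lemma gives
$$
|X(z)-X(z_0)|\le1-|X(z_0)|^2\le\ep/\delta,
$$
and the same holds for $Z$. Now apply \eqref{bessel} at $z_0$. We find that the sum of \eqref{term} over $|\la-\la_0|\le\ep$ is at most $C(1+\sum_{|\la-\la_0|\le\ep}\rho)$.

In view of \eqref{trace}, it remains to count the centers. By \eqref{low}, at a center
$$
\ep\Im R(z_0)=\frac{\ep(1-|XZ|^2)}{2|1-XZ|^2}\ge\frac1{CK_0}.
$$
On the other hand, the centers are $\ep$-separated and bounded, so
$$
\sum_{\la_0}\ep\Im R(z_0)=\sum_\la\rho\sum_{\la_0}\frac{\ep^2}{(\la-\la_0)^2+\ep^2}\le C\sum_\la\frac\rho{1+\la^2}\le CK_0 .
$$
There are at most $CK_0^2$ centers, and \eqref{res} follows.

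{\it Step 3. Functions of $w(0)$.} Let $\Theta(\psi,\la,\omega)$ be a bounded real $C^1$ function on $L^2[-a,a]\times\R\times\C$, with derivative bounded by $Ce^{C\|\psi\|}$. Assume that it vanishes unless $|\la|\le1/\delta$ and $\delta\le|\omega|\le1/\delta$. We claim that
\begin{equation}\label{inf}
\int\frac d{ds}\Big|_{s=0}\Theta(\psi_s,\la,w_s)\,dm=0 .
\end{equation}

For fixed $\la_0$ and $\ep$ the function $\Theta(\psi,\la_0,\omega_\ep(\psi,\la_0))$ is regular by \eqref{low}--\eqref{grad}, uniformly in $\la_0$. Its derivative along $w$ is continuous in $\la_0$ by \eqref{ah}. Cut $[-1/\delta,1/\delta]$ into short intervals $I$, apply Lemma \ref{ibp} to each with $\la_0\in I$, add the results, and refine the partition. By dominated convergence
$$
\int\big(\partial_\psi\Theta\,[w]+\partial_\omega\Theta\,[d\omega_\ep[w]]\big)\,dm=0,
$$
where the derivatives of $\Theta$ are taken at $(\psi,\la,\omega_\ep)$.

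Write this as an integral over the finite measure $m_0$ on $|\la|\le1/\delta$. Only resonant eigenvalues contribute. By \eqref{xeq}, $\|w\|_{L^2[-a,a]}\le C\rho\,e^{C\|\psi\|}$. Together with \eqref{res} and \eqref{palm}, this shows that the new integrands are bounded in $L^{3/2}(m_0)$ uniformly in $\ep$. So we may let $\ep\to0$, and \eqref{lim} gives \eqref{inf}.

{\it Step 4. Functions of $N(0)$.} A point $(\psi,\la,\omega,n)$ of $L^2[-a,a]\times\R\times(\C\setminus0)\times\R$ determines functions $w,\rho,N$ on $[-a,a]$. They solve \eqref{xeq} and $N'=\rho$, with values $\omega,2|\omega|,n$ at zero. They depend smoothly on the point. Let $\OO_\delta$ be the set on which $\|\psi\|,|\la|,|\omega|,1/|\omega|$ are at most $1/\delta$ and $\delta\le N(x)\le1-\delta$ on $[-a,a]$. The union $\OO$ of these sets is open.

The formulas \eqref{dc} define a smooth flow on $\OO$, again denoted by $S_s$. For bounded $s$ it maps each $\OO_\delta$ into another such set, with bounded derivative. The map $\pi_a(\psi,\la)=(\psi,\la,w(0),N(0))$ from $\MH$ to $\OO$ intertwines the two flows. By \eqref{palm}, $m(\pi_a^{-1}\OO_\delta)<\infty$.

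Let $\Theta$ be a bounded $C^1$ function with bounded derivative which vanishes outside some $\OO_\delta$. For $a'>a$ substitute $\int_{-a'}^0\rho\,dx$ for its argument $n$. The result is a function of the kind considered in Step 3, on the interval $[-a',a']$. On $\MH$ the substituted quantity is $N(0)-N(-a')$. As $a'\to\infty$ it converges boundedly to $N(0)$, and by \eqref{seq} the same is true for its derivative in $s$. Hence \eqref{inf} gives
$$
\int\frac d{ds}\Big|_{s=0}\Theta\circ S_s\circ\pi_a\,dm=0 .
$$

This class of functions $\Theta$ is invariant under $S_s$. Therefore $\int\Theta\circ\pi_a\circ S_s\,dm$ does not depend on $s$. Since $\OO$ is open in a separable Hilbert space, such functions determine locally finite measures on $\OO$. So $m$ and its image under $S_s$ agree on the $\sigma$-algebra generated by $\pi_a$, and they are $\sigma$-finite on it. As $a\to\infty$ these $\sigma$-algebras increase and generate the Borel sets of $\MH$. \qed

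\subsection{Invariant functions.}
We prove Theorem \ref{S}(ii). We may assume that $F$ is real. Let $G$ be a cylinder function. Since $G\notin L^1(m)$, part (i) does not immediately give $\int F\,dG[w]\,dm=0$. We use a slowly varying cutoff, as in the Mermin--Wagner argument.

{\it Step 1. A finite flux.} Put $\tau(x)=\log\big(N(x)/(1-N(x))\big)$. Then $\tau\circ S_s=\tau+s$. We have $N(1-N)=k(\tau)$, where $k(\tau)=e^\tau(1+e^\tau)^{-2}$ has integral one, and $\tau'k(\tau)=\rho$. For a bounded interval $I$ and $\delta>0$ let
$$
\mathcal A=\{(\psi,\la):\ \la\in I,\ \liminf_{x\to+\infty}\tau(x)/x\ge\delta\}.
$$
This set is invariant under $S_s$ and under translations. By Lemma \ref{loc} it exhausts almost all of $\{\la\in I\}$ as $\delta\to0$.

Let $\Theta\ge0$ be invariant under $S_s$. Then
$$
\int\Theta\,k(\tau(0))\,dm=\iint\Theta\,k(\tau(0))\,k(\tau(x)+s)\,ds\,dm=\int\Theta\,k(\tau(x))\,dm,
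$$
where the last equality follows by applying $S_{-s}$ inside the integral. Take $\Theta=1_{\mathcal A}\,\tau'(x)$. The right side becomes $\int_{\mathcal A}\rho(x)\,dm=m_0(\mathcal A)$. Average over $0\le x\le L$ and apply Fatou's lemma. We get
\begin{equation}\label{flux}
\delta\int_{\mathcal A}N(0)(1-N(0))\,dm\le m_0(\mathcal A)<\infty .
\end{equation}

{\it Step 2. The cutoff.} Let $\chi\in C_0^\infty$, $0\le\chi\le1$, $\chi(0)=1$. Define on $\MH$ the function $\chi_L=\int\chi(x/L)\rho(x)\,dx$. It is integrable on $\mathcal A$ and tends boundedly to $1$ as $L\to\infty$. By \eqref{seq},
$$
\partial_s\chi_L=-\frac1L\int\chi'(x/L)N(1-N)\,dx .
$$
Both $G\chi_L$ and its derivative in $s$ are integrable on $\mathcal A$, and the signed measure $1_{\mathcal A}F\,dm$ is invariant under $S_s$. So $\int_{\mathcal A}F\,\partial_s(G\chi_L)\,dm=0$. This means that
$$
2\int_{\mathcal A}F\chi_L\,dG[w]\,dm=-\E\Big[FG\,\frac1L\int\chi'(x/L)\,Q\circ T_{x,0}\,dx\Big],
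$$
where $Q=\sum_\la1_{\mathcal A}N(0)(1-N(0))$ belongs to $L^1(\mu)$ by \eqref{flux}. Since $\int\chi'=0$, the right side tends to zero by the ergodic theorem. Letting $L\to\infty$ and then $\delta\to0$, we obtain $\int_{\la\in I}F\,dG[w]\,dm=0$ for every $I$. By \eqref{pois} the holomorphic function $\E[F\Lambda_G(z)]$ is real. Hence it is constant.

{\it Step 3. The expansion at infinity.} Let $z=i\kappa$, $\kappa\to+\infty$. By \eqref{ric},
$$
X(x)=\int_{-\infty}^xe^{-\kappa(x-y)}(\psi-\pb X^2)\,dy .
$$
So $X$, and likewise $Z$, is $O(\kappa^{-1})$ in every $L^r(\mu)$. By \eqref{low} and \eqref{green}, $U,W=O(\kappa^{-1})$ and $R=i/2+O(\kappa^{-2})$ in the same sense. Using \eqref{geq} twice we get, in distributions,
$$
U=\frac{\psi R}\kappa-\frac{(\psi R)'}{\kappa^2}+\frac{U''}{\kappa^2},\qquad W=-\frac{\pb R}\kappa-\frac{(\pb R)'}{\kappa^2}+\frac{W''}{\kappa^2}.
$$
The gradient $G_\psi$ is a linear combination of fixed test functions with bounded coefficients. Therefore
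$$
\E[F\Lambda_G(i\kappa)]=\frac{\rm const}\kappa-\frac i{2\kappa^2}\,\E\big[F\,dG[\psi']\big]+O(\kappa^{-3}).
$$
The left side is constant, so $\E[F\,dG[\psi']]=0$. Applied to the translates of $G$, this shows that $\E[F\cdot G\circ T_{x,0}]$ does not depend on $x$. Translations are mixing, so $\E[FG]=\E F\,\E G$. Cylinder functions are dense in $L^2(\mu)$, and thus $F$ is constant. \qed

\section{The Kolmogorov property.}

\subsection{The escape of eigenfunctions.}
Fix $(x_0,t_0)\ne(0,0)$ and put $T=T_{x_0,t_0}$. Let $r_a=\int_{-a}^a\rho\,dx$.

\begin{lem}\label{sum}
For $m$-almost every $(\psi,\la)$ and all $a$, the series $\sum_{n\in\mathbb Z}r_a\circ T^n$ converges.
\end{lem}

\begin{proof}
We may restrict $\la$ to a bounded interval. Then $r_a\in L^1(m)$ by \eqref{palm}. By Theorem \ref{vel} the median at the point $T^n(\psi,\la)$ is $n(v(\la)t_0-x_0)+o(n)$. By Lemma \ref{aver} the equation $v(\la)t_0=x_0$ has finitely many roots. By Lemma \ref{loc}, almost surely none of them is an eigenvalue. So almost every orbit visits the set $\mathcal B_k=\{|\text{median}|\le k\}$ finitely often.

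Let $\mathcal B_k^*$ consist of the points of $\mathcal B_k$ which never return to $\mathcal B_k$. The sets $T^n\mathcal B_k^*$ are disjoint, so
$$
\int_{\mathcal B_k^*}\sum_nr_a\circ T^n\,dm\le\int r_a\,dm<\infty .
$$
Almost every orbit meets some $\mathcal B_k^*$, and the sum is constant along orbits.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i).}
Choose a countable family of functionals $\ell(\psi)=\Re\int\phi\psi\,dx$, $\phi\in C_0^\infty$, which separates continuous potentials. By Lemma \ref{comm},
$$
|\ell(T^n\psi_s)-\ell(T^n\psi)|\le C_\ell\,e^{|s|}\,r_a(T^n(\psi,\la)),
$$
where $[-a,a]$ contains the support of $\phi$. By Lemma \ref{sum} the right side is summable in $n$, for almost every $(\psi,\la)$.

For such a point and an integer $k$, consider the numbers $c$ with
$$
|\ell(T^n\psi)-c|\le k\,r_a(T^n(\psi,\la))\qquad\text{for infinitely many }n .
$$
By Borel--Cantelli they form a Lebesgue null set. By Fubini's theorem almost every $c\in\R$ therefore has the following property. For $m$-almost all $(\psi,\la)$ and all $s$, the numbers $\ell(T^n\psi_s)$ and $\ell(T^n\psi)$ lie on the same side of $c$ for all large $n$.

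For each $\ell$ take a countable dense set of such $c$, and enumerate all the sets $\{\ell>c\}$. Let $\mathcal P_j$ be the partition generated by the first $j$ of them. These partitions increase and generate the Borel $\sigma$-algebra of $\MM$.

The $\mathcal P_j$-itineraries of $\psi$ and $\psi_s$ agree from some moment on. Hence the indicator $F$ of any set in $\bigcap_n\bigvee_{k\ge n}T^{-k}\mathcal P_j$ satisfies $F(\psi_s)=F(\psi)$ almost everywhere. By Theorem \ref{S}(ii) this tail $\sigma$-algebra is trivial.

We finish with the Rokhlin--Sinai theory \cite[\S\S 11--13]{Ro}. The tail of a finite partition is the Pinsker algebra of the factor which it generates. An increasing limit of factors with trivial Pinsker algebra has trivial Pinsker algebra. The latter property is equivalent to the Kolmogorov property. \qed

\subsection{Proof of Theorem \ref{main}(ii).}
We use induction on $k$, the case $k=0$ being trivial. We may assume that the $G_j$ are cylinder functions and that $(x_0,t_0)=(0,0)$. Take a sequence of configurations $P_j^n=(x_j^n,t_j^n)$ whose mutual distances tend to infinity, and put
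$$
F_n=\prod_{j=1}^kG_j\circ T_{P_j^n}.
$$
It suffices to prove the assertion along a subsequence. So we may assume that $F_n\to F$ in the weak-$*$ topology of $L^\infty(\mu)$, and that each direction $P_j^n/|P_j^n|$ has a limit $(\bar x_j,\bar t_j)$.

As in Lemma \ref{sum}, $v(\la)\bar t_j\ne\bar x_j$ for $m$-almost all $(\psi,\la)$. By Theorem \ref{vel} all quantiles of the eigenfunction, seen from $P_j^n$, then go to the same end of the line. Thus $r_a\circ T_{P_j^n}\to0$. By Lemma \ref{comm}, $F_n\circ S_s-F_n\to0$ boundedly and $m$-almost everywhere.

Let $\Theta\in L^1(m)$. Then $\sum_\la\Theta\in L^1(\mu)$, so $\int\Theta F_n\,dm\to\int\Theta F\,dm$. By Theorem \ref{S}(i) the same applies to $\Theta\circ S_{-s}$. Therefore
$$
\int\Theta\,(F\circ S_s-F)\,dm=\lim_n\int\Theta\,(F_n\circ S_s-F_n)\,dm=0 .
$$
By Theorem \ref{S}(ii) the function $F$ is constant. Its value is $\lim\E F_n$, which equals $\prod_{j\ge1}\E G_j$ by the induction hypothesis. Hence $\E[G_0F_n]\to\prod_{j\ge0}\E G_j$. \qed

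\begin{rem}
There is no conflict between Theorem \ref{main} and the conservation of the spectrum. The set of eigenvalues is invariant. The theorem implies that no measurable rule selects one of them in a way which is invariant in time. Each eigenvalue is carried off to infinity by its eigenfunction.
\end{rem}

\begin{rem}
The proof gives no rate of mixing. It also does not decide whether the flow is Bernoulli.
\end{rem}

\begin{thebibliography}{MV2}

\bibitem[A]{A} A. Aggarwal, \emph{Effective velocities in the Toda lattice}, arXiv:2503.11407.

\bibitem[AN]{AN} A. Aggarwal and M. Nicoletti, \emph{Fluctuations for the Toda lattice}, arXiv:2604.14346.

\bibitem[AGL]{AGL} M. Aizenman, S. Goldstein and J. L. Lebowitz, \emph{Ergodic properties of an infinite one dimensional hard rod system}, Comm. Math. Phys. 39 (1975).

\bibitem[Be]{Be} V. L. Berezinskii, \emph{Kinetics of a quantum particle in a one-dimensional random potential}, Soviet Phys. JETP 38 (1974).

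\bibitem[B1]{B1} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).

\bibitem[B2]{B2} J. Bourgain, \emph{Invariant measures for NLS in infinite volume}, Comm. Math. Phys. 210 (2000).

\bibitem[BS]{BS} B. Bringmann and G. Staffilani, \emph{Invariant Gibbs measures for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume}, arXiv:2505.22478.

\bibitem[CH]{CH} J.-M. Combes and P. D. Hislop, \emph{Localization for some continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. 124 (1994).

\bibitem[CFS]{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.

\bibitem[DS]{DS} E. B. Davies and B. Simon, \emph{Ultracontractivity and the heat kernel for Schr\"odinger operators and Dirichlet Laplacians}, J. Funct. Anal. 59 (1984).

\bibitem[KMV]{KMV} R. Killip, J. Murphy and M. Vi\c{s}an, \emph{Invariance of white noise for KdV on the line}, Invent. Math. 222 (2020).

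\bibitem[Ko]{Ko} S. Kotani, \emph{Lyapunov exponents and spectra for one-dimensional random Schr\"odinger operators}, Contemp. Math. 50 (1986).

\bibitem[LS]{LS} B. M. Levitan and I. S. Sargsjan, \emph{Sturm--Liouville and Dirac Operators}, Kluwer, 1991.

\bibitem[Mc]{Mc} H. P. McKean, \emph{Statistical mechanics of nonlinear wave equations. 3. Metric transitivity for hyperbolic sine-Gordon}, J. Statist. Phys. 79 (1995).

\bibitem[MV1]{MV1} H. P. McKean and K. L. Vaninsky, \emph{Statistical mechanics of nonlinear wave equations}, in Trends and Perspectives in Applied Mathematics, Springer, 1994.

\bibitem[MV2]{MV2} H. P. McKean and K. L. Vaninsky, \emph{Cubic Schr\"odinger: the petit canonical ensemble in action-angle variables}, Comm. Pure Appl. Math. 50 (1997).

\bibitem[Ro]{Ro} V. A. Rokhlin, \emph{Lectures on the entropy theory of measure-preserving transformations}, Russian Math. Surveys 22:5 (1967).

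\bibitem[Ru]{Ru} D. Rudolph, \emph{A two-valued step coding for ergodic flows}, Math. Z. 150 (1976).

\bibitem[Si]{Si} Ya. G. Sinai, \emph{Ergodic properties of a gas of one-dimensional hard rods with an infinite number of degrees of freedom}, Funct. Anal. Appl. 6 (1972).

\bibitem[Te]{Te} G. Teschl, \emph{Deforming the point spectra of one-dimensional Dirac operators}, Proc. Amer. Math. Soc. 126 (1998).

\bibitem[V]{V} K. L. Vaninsky, \emph{The Atiyah--Hitchin bracket for the cubic nonlinear Schr\"odinger equation. II. Periodic potentials}, arXiv preprint, 2004.

\bibitem[VS]{VS} K. L. Volkovysskii and Ya. G. Sinai, \emph{Ergodic properties of an ideal gas with an infinite number of degrees of freedom}, Funct. Anal. Appl. 5 (1971).

\bibitem[ZL]{ZL} L. Zhang and B. Liu, \emph{Mixing of the white noise KdV flow on the line}, arXiv:2612.17147.

\end{thebibliography}
\end{document}
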